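\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathsf p}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sp}{\mathcal S}
\newcommand{\wM}{\widetilde M}
\DeclareMathOperator{\Loc}{Loc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title{Generic exponential growth of closed Reeb orbits\\ on spherizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

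\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least two. Heistercamp bounded the number of closed Reeb orbits on a generic fiberwise starshaped hypersurface $\Si\subset T^*M$ from below by the homology of the free loop space of $M$. For spheres, tori, Lie groups and their products this bound is at best polynomial. We show that the number of closed orbits grows exponentially for a $C^\infty$-open and dense set of $\Si$ whenever $\pi_1(M)$ is virtually solvable or linear, in particular for every simply connected $M$. The same holds for arbitrary $\pi_1(M)$ if $M$ has a nonzero spherical rational homology class of degree at least two. No convexity is assumed. The main step is to give every long hyperbolic closed orbit a homoclinic orbit by a $C^\infty$-small perturbation.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $\lambda=p\,dq$ be the Liouville form on $T^*M$. A hypersurface $\Si\subset T^*M$ is \emph{fiberwise starshaped} if $\Si=\{r=1\}$ for a smooth positive function $r$, defined off the zero section and fiberwise homogeneous of degree one. On $\Si$ the Hamiltonian flow of $r$ is the \emph{Reeb flow} of $\lambda|_\Si$, and every Reeb flow on the spherization of $T^*M$ arises in this way. We write $\Sp(M)$ for the space of these hypersurfaces with the $C^\infty$-topology. The purpose of this paper is to show that a generic $\Si$ has exponentially many closed orbits even when the free loop space of $M$ has very little homology.

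\subsubsection*{The free loop space}

Let $\mathcal O_R(\tau)$ be the set of simple closed Reeb orbits of period at most $\tau$, and put
\[
N_R=\liminf_{\tau\to\infty}\frac{\log\#\mathcal O_R(\tau)}{\tau},\qquad
n_R=\liminf_{\tau\to\infty}\frac{\log\#\mathcal O_R(\tau)}{\log\tau}.
\]
Filter the free loop space $\La M$ by the length in a Riemannian metric $g$ whose unit codisc bundle contains $\Si$. Let $E(M)$ and $e(M)$ be the exponential and the polynomial growth rate of the number of its components, and $C(M,g)$ and $c(M,g)$ those of its homology. Heistercamp \cite[Theorems A and B]{He} proved that
\begin{align}
N_R&\ge E(M), & n_R&\ge e(M)-1 &&\text{for every }\Si,\label{e:HA}\\
N_R&\ge C(M,g), & n_R&\ge c(M,g)-1 &&\text{for generic }\Si,\label{e:HB}
\end{align}
where generic means that all closed orbits are nondegenerate; see also \cite{MMP}. By the recent work \cite{GHLL}, $C(M,g)>0$ for simply connected rationally hyperbolic manifolds. For spheres, tori, compact Lie groups and their products, however, $c(M,g)$ is finite.

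\subsubsection*{Formulation of the results}

Consider the following condition on $M$.
\begin{itemize}
\item[(H)] For some finite covering $M'\to M$, some $m\ge2$ and some prime $\pp>n$, the Hurewicz map $\pi_m(M')\to H_m(M';\F_\pp)$ is nonzero.
\end{itemize}
It holds as soon as $\pi_m(M)\to H_m(M;\Q)$ is nonzero for some $m\ge2$.

\begin{thmA}
Let $M$ be a closed connected manifold of dimension at least two. Assume that $\pi_1(M)$ is virtually nilpotent (for instance finite), or that $M$ satisfies {\rm(H)}. Then the hypersurfaces that carry a hyperbolic closed orbit with a transverse homoclinic orbit form an open and dense subset of $\Sp(M)$. For all of them
\[
N_R>0,\qquad n_R=\infty,
\]
and the Reeb flow has positive topological entropy.
\end{thmA}

When $\pi_1(M)$ is large, \eqref{e:HA} takes over, and we obtain the following.

\begin{cor}
{\rm(i)} If $\pi_1(M)$ is virtually solvable, linear or acylindrically hyperbolic, then $N_R>0$ on an open and dense subset of $\Sp(M)$.

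{\rm(ii)} If $\pi_1(M)$ does not have intermediate growth, then the topological entropy is positive on an open and dense subset of $\Sp(M)$.
\end{cor}

The main step is a $C^\infty$ connecting theorem. Fix a Riemannian metric on $M$ and put $\|\Si\|=\max_\Si|p|$.

\begin{thmB}
Let $M$ be as in Theorem A. There is a constant $\kappa$ with the following property. If $\ga$ is a hyperbolic simple closed orbit on $\Si\in\Sp(M)$ of period larger than $\kappa\|\Si\|$, then there are hypersurfaces arbitrarily close to $\Si$, and equal to $\Si$ near $\ga$, on which $\ga$ has a transverse homoclinic orbit. For a residual set of $\Si$, all but finitely many hyperbolic simple closed orbits have transverse homoclinic orbits.
\end{thmB}

Here is the plan of the proof. We push $\Si$ outwards everywhere except near $\ga$. The action of a high iterate $\ga^k$ stays fixed. If no homoclinic orbit appears, then long closed orbits other than iterates of $\ga$ spend a long time away from $\ga$, so their actions rise very fast. It follows that the local homology of $\ga^k$ survives in a large action window. On the other hand, inserting a bounded family of loops changes the action by a bounded amount. With suitable coefficients this shows that nothing survives in a large window.

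\begin{rmk}
For $n=2$, generic positivity of entropy is due to Colin--Dehornoy--Hryniewicz--Rechtman \cite{CDHR}. In higher dimensions, Contreras \cite{Co} obtained horseshoes for geodesic flows by perturbations that are $C^2$-small in the metric (see also the footnote in \cite{CM}). Contreras--Mazzucchelli \cite{CM} obtained them by $C^\infty$-small perturbations when there is a closed geodesic that is minimal in the sense of Aubry--Mather theory. This is the closest earlier work. It also uses a conformal factor that vanishes on the orbit, and it inserts spheres of loops as in Bangert--Hingston \cite{BH}. Our orbits have no minimizing property and our hypersurfaces need not be convex. The monotone deformation is a homological form of Struwe's trick \cite{St}. The coefficients are inspired by the vanishing theorems of \cite{AFO,BDHO}, and the study of action windows around iterates of a hyperbolic orbit by \cite{GG1,CGGM}. The treatment of non-hyperbolic orbits goes back to Zehnder \cite{Ze} and Newhouse \cite{Ne}.
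\end{rmk}

\subsubsection*{The simply connected case}

To apply Theorem B one needs a long orbit. Hingston \cite{Hi} proved that a simply connected manifold with the rational homotopy type of a rank one symmetric space has infinitely many closed geodesics if all of them are hyperbolic; see also Rademacher \cite{Ra}. We adapt their use of the cyclic symmetry to Reeb flows.

\begin{thmC}
Let $M$ be closed and simply connected. If all closed orbits on $\Si\in\Sp(M)$ are hyperbolic and have non-negative Maslov index, then $\Si$ carries infinitely many simple closed orbits.
\end{thmC}

\subsubsection*{Two questions}

\begin{itemize}
\item[I.] Is $N_R>0$ generically on \emph{every} closed manifold? We do not prove this. A counterexample would violate (H), and its fundamental group would have $E(M)=0$ without being virtually nilpotent.
\item[II.] Does \eqref{e:HB} hold for all $\Si$? We leave this open as well. In Theorem A genericity cannot be dropped, nor replaced by nondegeneracy; see Section \ref{s:eval}.
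\end{itemize}

Section \ref{s:tools} collects the tools. Section \ref{s:loc} studies the monotone deformation, and Section \ref{s:ins} the insertion of loops. Theorems A, B and C are proved in Section \ref{s:proofs}. Section \ref{s:eval} contains examples and the proof of the Corollary, and the appendix deals with non-hyperbolic orbits.

\section{Definitions and tools}\label{s:tools}

\subsection{Perturbations of hypersurfaces}\label{s:pert}

Near a short orbit segment there are symplectic coordinates $(z,t,e)$ in which $\Si=\{e=0\}$ and the orbits are the $t$-lines. Replacing $\Si$ by the graph $\{e=-K_t(z)\}$ of a small compactly supported function composes the transition map with the time-one map of $K$. In this way small Hamiltonian perturbations of transition maps are realized by small perturbations of $\Si$.

\begin{lem}\label{l:trans}
A homoclinic orbit of a hyperbolic closed orbit $\ga$ can be made transverse by an arbitrarily small perturbation supported away from $\ga$. The existence of a transverse homoclinic orbit is an open condition, and it implies $N_R>0$ and positive topological entropy.
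\end{lem}

\begin{proof}
Take a flow box that misses $\ga$ and is crossed once by the homoclinic orbit, at $z=0$. Let $K_t$ be a multiple of a generic small quadratic form near $z=0$. The homoclinic orbit persists, and the tangent spaces along it of the stable and unstable manifolds, which are Lagrangian in the section, become transverse. The rest is the Smale--Birkhoff theorem \cite[Section 6.5]{KH}.
\end{proof}

\subsection{Discrete action and Maslov index}\label{s:disc}

We recall Chaperon's method \cite{Ch}; see \cite{Kr} for cotangent bundles. The action of a trajectory of a Hamiltonian $K$ is $\int\lambda-K\,dt$. For a function $W$ on $T^*M$ put
\[
S(q,p,v)=p(v)-W(q,p),\qquad p\in T_q^*M,\ v\in T_qM .
\]
For short $v$ we view $S$ as a function of $q$, $Q=\exp_qv$ and $p$. Where $v=\partial_pW(q,p)$, the covectors $z=-\partial_qS\in T^*_qM$ and $z'=\partial_QS\in T_Q^*M$ are defined. We say that $W$ \emph{generates} $\psi$ if $(q,p)\mapsto z$ is a diffeomorphism and $z'=\psi(z)$.

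The cotangent lift of $(q,v)\mapsto(q,Q)$ and the canonical isomorphism $T^*TM\cong T^*T^*M$ identify the graph of the identity with the zero section of $T^*T^*M$. Hence the time-one map of a $C^1$-small Hamiltonian isotopy, supported in a fixed compact set, is generated by a function $W$ with $dW$ small and compactly supported. We normalize $W$ so that $S$ equals the action of the trajectory from $z$ to $z'$. If the Hamiltonian $K$ depends on a parameter $s$, comparing the first variations of $S$ and of the action gives
\begin{equation}\label{e:HJ}
\partial_sW(q,p)=\int\partial_sK\,dt\qquad\text{along the trajectory starting at }z.
\end{equation}
In particular the time-$\tau$ map of $H$ has $W=\tau H+O(\tau^2)$ in $C^1$ on compact sets. Where $H$ is a function of $|p|$, one has $W=\tau H$.

Let $W_i$ generate $\psi_i$ for $i\in\Z/N$. The \emph{discrete action} is
\begin{equation}\label{e:disc}
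\sum_{i\in\Z/N}\ p_i\bigl(\exp_{q_i}^{-1}q_{i+1}\bigr)-W_i(q_i,p_i).
\end{equation}
Its critical points are the cycles $z_{i+1}=\psi_i(z_i)$, and its critical values are their actions. The kernel of the Hessian is the space of fixed vectors of $d(\psi_{N-1}\circ\dots\circ\psi_0)$.

For orientable $M$ let $\mu(\ga)\in\Z$ be the Maslov index of a nondegenerate closed Reeb orbit. This is the Conley--Zehnder index in a trivialization adapted to the vertical distribution, and for a closed geodesic it is the Morse index. If $\ga$ is hyperbolic, then $\mu(\ga^k)=k\mu(\ga)$. We use the index theorem for generating functions \cite{Vi1,RS} in the following form.

\begin{lem}\label{l:index}
Let $M$ be orientable, and let the $\psi_i$ be maps of the flow of $r^2/2$ for small times $\tau_i\ge0$. A periodic orbit that covers a hyperbolic Reeb orbit $\ga$ exactly $k$ times gives a nondegenerate critical circle of \eqref{e:disc} of Morse index $nN+k\mu(\ga)$.
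\end{lem}

\subsection{The topology of the base}

Condition (H) passes to further finite coverings, so we always take $M'$ orientable and $M'\to M$ regular. The same applies to the following condition.
\begin{itemize}
\item[(N)] For some finite covering $M'\to M$ the group $\pi_1(M')$ is torsion-free nilpotent, and $\pi_m(M')\otimes\Q=0$ for all $m\ge2$.
\end{itemize}

\begin{lem}\label{l:dich}
If $\pi_1(M)$ is virtually nilpotent, then $M$ satisfies {\rm(H)} or {\rm(N)}.
\end{lem}

\begin{proof}
We may assume that $\pi=\pi_1(M)$ is torsion-free nilpotent. We use three facts. First, $\Z[\pi]$ is Noetherian, and a finitely generated $\Z[\pi]$-module becomes free over $\Z[1/d]$ after inverting some integer $d$. Second, simple $\F_\pp[\pi]$-modules are finite. For these see \cite{Ha}. Third, every class in $H^j(\pi;\F_\pp)$, $j>0$, vanishes on some subgroup of finite index \cite[I.2.6]{Se}.

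Suppose that (N) fails. Let $m\ge2$ be minimal with $H_m(\wM;\Q)\ne0$, where $\wM$ is the universal cover. The modules $H_i(\wM;\Z)$ are finitely generated. So for a large prime $\pp$ they are torsion groups without $\pp$-torsion for $0<i<m$, and $H_m(\wM;\F_\pp)\ne0$. By the Hurewicz theorem modulo this Serre class, $\pi_m(M)\to H_m(\wM;\F_\pp)$ is onto. The target has a simple quotient module, which is finite. After passing to a finite covering there is therefore a nonzero $\pi$-invariant class in $H^m(\wM;\F_\pp)$. In the Cartan--Leray spectral sequence, the only obstruction to extending it to $M$ lies in $H^{m+1}(\pi;\F_\pp)$. It vanishes on a further finite covering, which proves (H).
\end{proof}

\begin{lem}\label{l:group}
Assume {\rm(H)}. There are a simply connected topological group $\Gamma$, a map $\Psi\colon M'\to\Gamma$, a field $\F$ of characteristic $\ne2$, and a reduced class of even degree in $H_*(\Omega^2M';\F)$ whose image $\xi$ in the Pontryagin ring $H_*(\Omega^2\Gamma;\F)$ is not nilpotent.
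\end{lem}

\begin{proof}
Choose $\omega\in H^m(M';\F_\pp)$ and $\sigma\colon S^m\to M'$ with $\omega(\sigma)=1$. If $m=2$, let $\Gamma=K(\Z/\pp,2)$, $\Psi=\omega$ and $\F=\Q$. The class $[\sigma]-[\mathrm{const}]$ of degree zero maps to $t-1\in\Q[t]/(t^\pp-1)$.

Let $m\ge3$ and $\F=\F_\pp$. Let $\Gamma$ be a topological group of the homotopy type of $\Omega^\infty\Si^\infty(S^m\cup_\pp e^{m+1})$. Then $\pi_m(\Gamma)=\Z/\pp$, and the other homotopy groups vanish below degree $m+2\pp-3>n$. So $\omega$ lifts to a map $\Psi\colon M'\to\Gamma$, and $\Psi\circ\sigma$ is the bottom cell. The homology of $\Omega^2\Gamma\simeq\Omega^\infty\Si^\infty(S^{m-2}\cup_\pp e^{m-1})$ is the free graded commutative algebra on the admissible Dyer--Lashof operations of sufficient excess on the two cells \cite[I.4]{CLM}. Let $\theta$ be the bottom class. For $m$ even take $\xi=\theta$, and for $m$ odd take $\xi=\beta Q^{(m-1)/2}\theta$. In both cases $\xi$ is a polynomial generator, and it comes from $H_*(\Omega^2S^m;\F_\pp)$ by \cite[III.3]{CLM}.
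\end{proof}

In case (N) we let $\Gamma$ be the trivial group and $\F=\Q$.

\section{A monotone deformation}\label{s:loc}

\subsection{Relevant Hamiltonians}

Let $\ga$ be a hyperbolic simple closed orbit on $\Si=\{r=1\}$. Choose a compact neighborhood $U\subset\Si$ of $\ga$ in which $\ga$ is the only complete orbit, and such that every half-orbit in $U$ is asymptotic to $\ga$. For small $U$ this remains true for all $C^1$-close vector fields that agree with the Reeb field near $\ga$.

Let $h\colon\Si\to[0,\log2]$ be a $C^\infty$-small function whose zero set is a neighborhood of $\ga$ contained in the interior of $U$. Extend $h$ homogeneously of degree zero and put
\[
r_s=e^{-sh}r,\qquad\Si_s=\{r_s=1\},\qquad s\in[0,1].
\]
We identify $\Si_s$ with $\Si$ radially. Throughout this section we assume:
\begin{itemize}
\item[$(*)$] For no $s\in[0,1]$ does $\ga$ have a homoclinic orbit on $\Si_s$.
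\end{itemize}

\begin{lem}\label{l:slow}
For every $L$, each closed Reeb orbit $y$ on some $\Si_s$ with $\int_yh\le L$ and with sufficiently large, not necessarily minimal, period is an iterate of $\ga$.
\end{lem}

\begin{proof}
Otherwise there are such orbits $y_j$ on $\Si_{s_j}$, with periods tending to infinity and $y_j(0)\notin U$. A subsequence converges to an orbit $y\ne\ga$ on some $\Si_s$ with $\int_\R h(y(t))\,dt\le L$. Since $h\circ y$ is Lipschitz, it tends to zero as $|t|\to\infty$. So $y(t)\in U$ for large $|t|$, and $y$ is homoclinic to $\ga$.
\end{proof}

From now on we lift everything to $M'$. The orbits $\ga_1,\dots,\ga_u$ over $\ga$ have a common minimal period $\ell$, at least that of $\ga$, and a common index $\mu$.

Choose a smooth non-decreasing function $\chi$ that vanishes near $0$, equals $t^2/2$ on $[\frac12,2]$ and is constant on $[3,\infty)$. Choose a smooth function $\rho\ge0$ with zero set $[\frac18,2]$ and $|\rho'|\le\frac12$. Put $\chi_s=\chi-s\,\rho\circ\chi$ and $H_s=\chi_s(r_s)$. Then
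\begin{equation}\label{e:ds}
-\partial_sH_s=\rho(\chi(r_s))+\chi_s'(r_s)\,r_s\,h,
\end{equation}
and both terms are non-negative. We study orbits of period $T=k\ell$, where $k$ is a large \emph{odd} integer. The iterate $\ga_l^{k+j}$, placed on the level $r=(k+j)/k$, is such an orbit. Its action is
\[
c+e_j,\qquad\text{where}\quad c=\frac{k\ell}2,\quad e_j=j\ell+\frac{j^2\ell}{2k}.
\]

\begin{lem}\label{l:slow2}
Given $K$ and $L$, the following holds for large $k$. Every $T$-periodic orbit of some $H_s$ with action in $[c-K,c+K]$ and with $-\int_0^T\partial_sH_s\,dt\le L$ is one of the $\ga_l^{k+j}$ with $|j|\le2K/\ell$.
\end{lem}

\begin{proof}
The orbit lies on a level $r_s=t$, and $\rho(\chi(t))\le L/T$ by \eqref{e:ds}. So $t$ is within $o(1)$ of $[\frac12,2]$, and the action is $T(t\chi_s'(t)-\chi_s(t))=T(t^2/2+o(1))$. Hence $t=1+o(1)$. The corresponding Reeb orbit on $\Si_s$ has period $tT$ and satisfies $\int h\le2L$. Project it to $M$ and apply Lemma \ref{l:slow}. Finally, $|e_j|\ge|j|\ell/2$.
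\end{proof}

\subsection{The action functional}

We add a free path after each step of the discrete action, so that loops can be inserted later. Put $R=12\|\Si\|$. Then $\{r_s\le3\}\subset\{|p|\le R/2\}$. For a path $\beta\in W^{1,2}([0,1],M')$ put
\[
\|\beta\|^2=\int_0^1|\dot\beta|^2\,dt,\qquad
\E(\beta)=R\Bigl(\sqrt{\ep^2+\|\beta\|^2}-\ep\Bigr).
\]
With fixed endpoints, the critical points of $\E$ are the geodesics. Their momenta $R\dot\beta/\sqrt{\ep^2+\|\beta\|^2}$ at the two ends are related by the time-one map $\Phi$ of
\[
G=\ep\bigl(R-\sqrt{R^2-|p|^2}\bigr),\qquad|p|<R,
\]
and $\E(\beta)$ is the action of the trajectory of $G$. Let $G_0$ be $\ep$ times a fixed function of $|p|$, equal to $G$ for $|p|\le R/2$ and constant for $|p|\ge R$. Let $\Phi_0$ be its time-one map.

Fix $\ep$ small, and $\tau=\ell/N_0$ with $N_0$ large and even. Let $W_s$ generate $\psi_s=\Phi_0^{-1}\circ\varphi^\tau_{H_s}$. With $N=kN_0$ define
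\begin{gather*}
X=\bigl\{(q_i,p_i,v_i,\beta_i)_{i\in\Z/N}\ \big|\ \beta_i(0)=\exp_{q_i}v_i,\ \ \beta_i(1)=q_{i+1}\bigr\},\\
f_s=\sum_i\ p_i(v_i)-W_s(q_i,p_i)+\E(\beta_i).
\end{gather*}
Here $p_i\in T^*_{q_i}M'$ and $v_i\in T_{q_i}M'$ are arbitrary. With the metric induced by the Sasaki and $W^{1,2}$-metrics, $X$ is a complete Hilbert manifold. Let $z_i$ be the point that $W_s$ associates with $(q_i,p_i)$. By \eqref{e:HJ} and \eqref{e:ds},
\begin{equation}\label{e:mono}
\partial_sf_s=-\sum_i\int_0^\tau\partial_sH_s\bigl(\varphi^t_{H_s}(z_i)\bigr)\,dt\ \ge\ 0 .
\end{equation}
The critical points of $f_s$ are the cycles $z_{i+1}=\Phi\psi_s(z_i)$. On the invariant set $\{r_s\le3\}$ we have $\Phi\psi_s=\varphi^\tau_{H_s}$. So the critical points that meet this set are the $T$-periodic orbits of $H_s$ in it, and $f_s$ is their action.

\begin{lem}\label{l:PS}
Given $L$, the following holds for each large $k$. Every sequence of points $(x,s)\in X\times[0,1]$ with $\partial_sf_s(x)\le L$ and $\nabla f_s(x)\to0$ has a subsequence converging to a $T$-periodic orbit of some $H_s$.
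\end{lem}

\begin{proof}
We pass to subsequences freely. Varying the $p_i$ shows that $v_i-\partial_pW_s(q_i,p_i)\to0$, so all $v_i$ are short. An index with $r_s(z_i)\ge3$ contributes $\tau\rho(\chi(3))>0$ to \eqref{e:mono}. For large $k$ there is therefore an index $i$ with $r_s(z_i)\le3$. Then $s$ and $(q_i,p_i,v_i)$ converge, and the covector $\partial_QS$ of this step converges to $\psi_s(z_i)$, which has norm at most $R/2$.

Suppose that $\|\beta_i\|\to\infty$. Let $\zeta$ be the vector field along $\beta_i$ with $\zeta(1)=0$ and $\nabla_t\zeta=\dot\beta_i/\|\beta_i\|$. Then $|\zeta|\le1$. Together with the corresponding variation of $v_i$, it is a tangent vector to $X$ of bounded norm. The derivative of $f_s$ in this direction is at least
\[
R\|\beta_i\|/\sqrt{\ep^2+\|\beta_i\|^2}-R/2-o(1),
\]
which tends to $R/2$. This is a contradiction. So $\|\beta_i\|$ is bounded, and by the Palais--Smale condition for the energy, $\beta_i$ converges in $W^{1,2}$ to a geodesic.

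Varying $\beta_i(0)$ shows that the initial momentum of this geodesic is $\psi_s(z_i)$. Varying $q_{i+1}$ shows that the covector $-\partial_qS$ of the next step converges to $\Phi\psi_s(z_i)$. This covector is $Ap_{i+1}$ plus a bounded term, with $A$ close to the identity because $v_{i+1}$ is short. Hence $(q_{i+1},p_{i+1},v_{i+1})$ converges, and in the limit $z_{i+1}=\varphi^\tau_{H_s}(z_i)\in\{r_s\le3\}$. Now repeat the argument around the cycle.
\end{proof}

\begin{lem}\label{l:circles}
For fixed $j$ and large $k$, the orbit $\ga_l^{k+j}$ gives a nondegenerate critical circle of index $nN+(k+j)\mu$, near which $f_s$ does not depend on $s$. For $j=0$ its negative bundle is orientable.
\end{lem}

\begin{proof}
Independence of $s$ follows from \eqref{e:mono}. Near the circle, minimize over each $\beta_i$ with fixed endpoints. The minimum is nondegenerate, so index and nullity do not change. The same function results from the discrete action with $2N$ steps $\psi_s,\Phi_0,\psi_s,\Phi_0,\dots$ by maximizing over the momenta of the steps $\Phi_0$, which lowers the index by $nN$. In this discrete action we can shrink $G_0$ to zero without changing the composite map, and then Lemma \ref{l:index} applies.

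Since $k$ is odd, the shift of indices by $N/2$ is a symmetry that acts freely on the circle of $\ga_l^k$. So the negative bundle is pulled back under a double covering of circles, and is orientable.
\end{proof}

\subsection{The Localization lemma}

A point $x\in X$ determines a loop in $M'$ based at $q_0$, made of the arcs $\exp_{q_i}(tv_i)$ and the paths $\beta_i$. Let $E\to X$ be the fibration whose fiber over $x$ consists of the discs $D^2\to\Gamma$ bounded by the image of this loop under $\Psi$. The group $\Omega^2\Gamma$ acts on $E$ by pointwise multiplication, simply transitively on each fiber. For $B\subset A\subset X$ put
\[
\HH_*(A,B)=H_*(E|_A,E|_B;\F).
\]
This is a graded module over the graded commutative ring $\RR=H_*(\Omega^2\Gamma;\F)$. It has the usual exact sequences and excision, and it is invariant under deformations in $X$.

Let $\alpha=(\alpha_k)$ be a sequence of free homotopy classes of loops in $M'$. We restrict all sublevel sets to the points of $X$ whose loops lie in $\alpha_k$. Let $C_j$ be the union, possibly empty, of the circles of the $\ga_l^{k+j}$ in this class. Let $\Loc_j$ be the $\HH$-homology of its negative disc bundle relative to the boundary. A disc bounded by $\Psi(\ga_l)$ can be rotated and composed with $z\mapsto z^{k+j}$, which gives a section of $E$ over the circle. Hence each circle with orientable negative bundle contributes to $\Loc_j$ a free $\RR$-module with two generators, in the degrees
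\begin{equation}\label{e:deg}
j\mu\quad\text{and}\quad j\mu+1,
\end{equation}
and the other circles contribute zero. Here and below we lower all degrees by $nN+k\mu$.

A \emph{system} is a family of modules $V_k^s$ with compatible maps $V_k^{s'}\to V_k^s$ for $s\le s'$. We call it \emph{negligible} if for every $\eta>0$ and all sufficiently large $k$ all the maps $V_k^{s+\eta}\to V_k^s$ vanish. Subsystems, quotients and extensions of negligible systems are negligible, so we may compute modulo negligible systems. For bounded sequences $a_k<b_k$ the modules
\[
V(a,b)^s_k=\HH_*\bigl(\{f_s<c+b_k\},\{f_s<c+a_k\}\bigr)
\]
form a system, by \eqref{e:mono}. We write $V^\alpha(a,b)$ when the class matters.

\begin{lem}[Localization]\label{l:loc}
{\rm(i)} If the intervals $[a_k,b_k]$ contain no $e_j$, then $V(a,b)$ is negligible.

{\rm(ii)} For fixed $j$ and sufficiently small $\delta_k>0$, the system $V(e_j-\delta,e_j+\delta)$ is the direct sum of the $s$-independent system $\Loc_j$ and a negligible system.
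\end{lem}

\begin{proof}
(i) Given $\eta$, choose $L$ with $L\eta>\sup(b_k-a_k)$, and fix a large $k$. By Lemmas \ref{l:slow2} and \ref{l:PS} there is $\vartheta>0$ such that $|\nabla f_s|\ge\vartheta$ wherever $f_s-c\in[a_k,b_k]$ and $\partial_sf_s\le L$. The vector field
\[
Y_s=-\frac L\vartheta\,\frac{\nabla f_s}{\max(|\nabla f_s|,\vartheta)}
\]
is bounded and locally Lipschitz. Solve $\dot x=Y_{s+\eta-t}(x)$ for $0\le t\le\eta$, and put $F(t)=f_{s+\eta-t}(x(t))$. Then $F'=df(Y)-\partial_sf$ is a sum of two non-positive terms, and one of them is at most $-L$ as long as $F-c\in[a_k,b_k]$. Moreover $f_s(x(t))\le F(t)$. So the flow deforms the inclusion of the pair at $s+\eta$ into the pair at $s$ to a map into $\{f_s<c+a_k\}$.

(ii) If $C_j$ is empty, the proof of (i) applies. Otherwise write $c'=c+e_j$. By the Morse--Bott lemma, $C_j$ has a neighborhood $B(\varrho)=\{|x_+|\le\varrho,\ |x_-|\le\varrho\}$ on which $f_s=c'+|x_+|^2-|x_-|^2$ for all $s$. Choose $\delta<\varrho^2/4$ so small that $f_s$ drops by more than $2\delta$ along each gradient segment that crosses $B(\varrho/2)\setminus B(\varrho/4)$.

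Put $A_s^\pm=\{f_s<c'\pm\delta\}$. The set $D=\{x_-=0,\ |x_+|^2<\delta\}$ is closed in $A_s^+$ and misses $A_s^-$. Consider the exact sequence
\[
\HH_*(A_s^+\setminus D,A_s^-)\to\HH_*(A_s^+,A_s^-)\to\HH_*(A_s^+,A_s^+\setminus D).
\]
By excision the last term is $\Loc_j$, and the negative disc bundle splits the second map, compatibly with $s$. It remains to see that the first term is negligible. In $A^+_{s+\eta}\setminus D$, push the points of $B(\varrho)$ with $|x_-|\le\varrho/2$ radially in $x_-$ to $|x_-|=\varrho/2$. These points have $x_-\ne0$ and $|x_+|^2<\varrho^2/2$, so this deformation extends continuously by the identity. It does not increase $f$. Then apply the flow from (i), with $\vartheta$ chosen for the points outside the interior of $B(\varrho/4)$. By the choice of $\delta$, no trajectory reaches $B(\varrho/4)$ while $F\ge c'-\delta$. So all trajectories end in $A_s^-$.
\end{proof}

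\begin{prop}\label{p:survive}
Assume $(*)$. Let $\alpha_k$ be the class of $\ga_1^k$, and let $K>0$ with $K\notin\ell\Z$. Suppose that one of the following holds:
\begin{itemize}
\item[\rm(a)] $\ell>K$;
\item[\rm(b)] $\mu<0$;
\item[\rm(c)] no two distinct iterates of $\ga$ are freely homotopic in $M$.
\end{itemize}
Let $\iota\colon V(-K,\delta)\to V(-\delta,K)$ be induced by inclusion, with $\delta_k$ sufficiently small. Then for every nonzero $w\in\RR$ of even degree, the image of $w\cdot\iota$ is not negligible.
\end{prop}

\begin{proof}
We work modulo negligible systems, and claim that in the factorization
\[
V(-K,\delta)\to V(-\delta,\delta)=\Loc_0\to V(-\delta,K)
\]
of $\iota$ the first map is onto and the second is injective. This suffices, since by Lemma \ref{l:circles} the $s$-independent system $\Loc_0$ contains a free summand for every large $k$.

In cases (a) and (c), the systems $V(-K,-\delta)$ and $V(\delta,K)$ vanish by Lemma \ref{l:loc} and the exact sequences of triples, and the claim follows.

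In case (b), consider the boundary maps
\[
\partial\colon\Loc_j=V(e_j-\delta,e_j+\delta)\to V(a,e_j-\delta),\qquad a\in\{-K,-\delta\}.
\]
By Lemma \ref{l:loc} the target is a finite extension of systems $\Loc_i$ with $i<j$. By \eqref{e:deg} it therefore lives in degrees at least $(j-1)\mu\ge j\mu+1$. The generators of $\Loc_j$ are mapped to degrees at most $j\mu$, and $\partial$ is $\RR$-linear. So all these maps vanish, and the claim follows by crossing the levels $e_j$ one at a time.
\end{proof}

\section{Inserting loops}\label{s:ins}

Let $x\in X$, let $\beta=\beta_{N-1}$ be its last path, and let $\sigma$ be a loop based at $q_0$. We \emph{insert} $\sigma$ by replacing $\beta$ with the concatenation $\beta*\sigma$ in which $\sigma$ is given the time $1/(\|\beta\|+2)$. Then
\[
\|\beta*\sigma\|^2\le(\|\beta\|+2)(\|\beta\|+\|\sigma\|^2)\le(\|\beta\|+2+\|\sigma\|^2)^2 .
\]
Hence insertion raises $f_s$ by at most $R(2+\|\sigma\|^2)$. The energy of a concatenation is a convex function of the times given to its pieces. So the linear homotopies between two choices of these times, for instance from $\beta$ to $\beta*\mathrm{const}$, obey the same kind of bound as their ends.

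The constants $\kappa_0$ and $\kappa_1$ below come from fixed compact families of loops. They depend only on $M$, its metric and the data chosen in Section \ref{s:tools}, and not on $\Si$, $\ga$, $h$, $s$ or $k$.

\begin{prop}\label{p:H}
Assume {\rm(H)}. There are $\kappa_0$ and $\nu$ such that for all $a<b$ the map $V(a,b)\to V(a+\kappa_0R,b+\kappa_0R)$ induced by inclusion becomes zero after multiplication by $\xi^\nu$.
\end{prop}

\begin{proof}
Represent the class of Lemma \ref{l:group} by a reduced homology class $\zeta$ of a compact polyhedron $Z$ that parametrizes smooth based $2$-spheres in $M'$. Cover $M'$ by small balls $U_1,\dots,U_\nu$. For $q\in U_l$, move the base point of the spheres to $q$ along a path that depends smoothly on $q$. This gives loops $\sigma_{q,y,t}$ based at $q$, for $y\in Z$ and $t\in[0,1]$, which are constant for $t=0,1$. They satisfy $2+\|\sigma_{q,y,t}\|^2\le\kappa_1$ for some constant $\kappa_1$.

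For an open set $O\subset M'$ let $V_O(a,b)$ be defined using only the points of $X$ with $q_0\in O$. Suppose that $O\subset U_l$. Inserting $\sigma_{q_0,y,t}$, with a reparametrization at both ends, gives a closed path in $X$ that starts at $x$ and depends continuously on $(x,y)$. Along it $q_0$ is fixed and $f_s\le f_s(x)+\kappa_1R$. Transport in $E$ along this path attaches the sphere $\Psi(\sigma_{q_0,y,\cdot})$ to the disc. In a topological group, attaching a sphere is naturally homotopic, relative to the boundary, to pointwise multiplication by its translate to the unit. These translates form a family homotopic to the original map $Z\to\Omega^2\Gamma$.

So the action of $Z$ on $E$ is homotopic to the projection $E\times Z\to E$, at the cost of raising both levels by $\kappa_1R$. On cross products with $\zeta$, the action induces multiplication by $\xi$ and the projection induces zero. Thus $\xi$ annihilates $V_O$ after a shift by $\kappa_1R$.

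Put $O_l=U_1\cup\dots\cup U_l$, and consider the Mayer--Vietoris sequence
\[
V_{O_{l-1}}\oplus V_{U_l}\to V_{O_l}\to V_{O_{l-1}\cap U_l}.
\]
After multiplication by $\xi$ and one shift, every class in the middle comes from the left. By induction $\xi^l$ annihilates $V_{O_l}$ after $l$ shifts. Take $\kappa_0=\nu\kappa_1$.
\end{proof}

\begin{prop}\label{p:N}
Assume {\rm(N)}, and let $z\in\pi_1(M')$ be central. There are $0\le\kappa_1\le\kappa_0$ such that for all $\alpha$ and all $a<b$ the map of systems induced by inclusion factors as
\[
V^\alpha(a,b)\to V^{z\alpha}(a+\kappa_1R,b+\kappa_1R)\to V^\alpha(a+\kappa_0R,b+\kappa_0R).
\]
\end{prop}

\begin{proof}
The component $\La_zM'$ fibers over $M'$ by evaluation. Since $z$ is central, the fiber is homotopy equivalent to $\Omega\wM$, which is rationally acyclic. So there is a unique class $\zeta_z\in H_n(\La_zM';\Q)$ that evaluates to $[M']$. Evaluation takes the Chas--Sullivan product to the intersection product. Hence $\zeta_z\bullet\zeta_{z^{-1}}$ is the unit, the class of the constant loops.

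The construction of this product (see \cite{GH}) lets a class $\zeta\in H_n(Z;\Q)$, carried by a compact family $Z$ of smooth loops, act on the homology of sublevel pairs in $X$. One takes the cross product with $\zeta$ and caps with the Thom class of the diagonal of $M'$, pulled back by $q_0$ and the base point of the loop. Then one inserts the loop, conjugated by the short geodesic between these two points. This commutes with inclusions, hence with changing $s$, and it raises the levels by at most a constant times $R$.

The class of the constant loops acts as the inclusion. The homotopy showing that two successive actions agree with the action of the product only changes the times given to the pieces and the short connecting paths. The homology between $\zeta_z\bullet\zeta_{z^{-1}}$ and the unit lies in a compact family. So all three identities hold after raising the levels by a constant times $R$. The actions of $\zeta_z$ and $\zeta_{z^{-1}}$ are the required maps.
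\end{proof}

\section{Proofs of Theorem A and Theorem B}\label{s:proofs}

\subsection{Proof of Theorem B}

By Lemma \ref{l:dich}, $M$ satisfies (H) or (N). We prove a little more than is stated in Theorem B.

\begin{prop}\label{p:main}
Assume {\rm(H)} or {\rm(N)}. There is $\kappa$ such that $(*)$ fails whenever the period of $\ga$ exceeds $\kappa\|\Si\|$. Under {\rm(H)} it also fails if $\ga$ satisfies {\rm(b)} or {\rm(c)} of Proposition \ref{p:survive}.
\end{prop}

\begin{proof}
Assume $(*)$ and (H). Put $\kappa=24\kappa_0$, so that $\kappa\|\Si\|=2\kappa_0R$. Take $K\ge2\kappa_0R$ with $K\notin\ell\Z$, and with $K<\ell$ if the period of $\ga$ exceeds $\kappa\|\Si\|$. For $\delta_k<\kappa_0R$ the map $\iota\colon V(-K,\delta)\to V(-\delta,K)$ raises both levels by more than $\kappa_0R$. Proposition \ref{p:H} gives $\xi^\nu\cdot\iota=0$. As $\xi^\nu\ne0$, this contradicts Proposition \ref{p:survive}.

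Now assume $(*)$ and (N). The group $\pi=\pi_1(M')$ is nontrivial, since $H_n(\pi;\Q)=H_n(M';\Q)\ne0$. Fix a central element $z\ne1$, and let $d$ be the degree of $M'\to M$. Let $\kappa_0$ be the largest of the constants of Proposition \ref{p:N} for $z,\dots,z^d$. Put $\kappa=24\kappa_0$ and $K=2\kappa_0R<\ell$.

Let $a\in\pi$ represent $\ga_1$. For large $k$ the elements $z^ja^k$, $0\le j\le d$, are pairwise non-conjugate. Indeed, suppose that $z^ja^k=xa^kx^{-1}$ with $0<j\le d$. Roots are unique in the Malcev completion, so $z^{j/k}=xax^{-1}a^{-1}\in\pi$. This is impossible for large $k$, because $\pi$ is discrete.

There are at most $d$ orbits $\ga_l^k$, and $\ga_1^k$ lies in the class of $a^k$. Hence, along a subsequence of $k$, there is a fixed $j\in\{1,\dots,d\}$ such that the class $z^j\alpha_k$ contains none of them. By Lemma \ref{l:loc} the system $V^{z^j\alpha}(-K+\kappa_1R,\delta+\kappa_1R)$ is negligible. By Proposition \ref{p:N} the map $\iota$ factors through it. This contradicts Proposition \ref{p:survive} with $w=1$, which holds equally along a subsequence.
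\end{proof}

Since $h$ is arbitrarily small and vanishes near $\ga$, Proposition \ref{p:main} and Lemma \ref{l:trans} give the first assertion of Theorem B.

For the second, fix an integer $T$. On an open and dense subset of $\Sp(M)$ the closed orbits of period at most $T$ are nondegenerate, have simple multipliers and have period different from $T$. Locally they form finitely many continuous families, each either always or never hyperbolic. For a hyperbolic family, consider the open set where its period exceeds $\kappa\|\Si\|$. By the first assertion it has a transverse homoclinic orbit on an open and dense subset of this set. Now intersect over all $T$, and note that a nondegenerate $\Si$ has only finitely many orbits of period at most $\kappa\|\Si\|$. \qed

\subsection{Proof of Theorem A}

\begin{lem}\label{l:zero}
Suppose that $\Si$ has finitely many simple closed orbits, all hyperbolic, and let $M'\to M$ be a finite orientable covering. If $M'$ is not simply connected, then some closed orbit over $M'$ has index zero. If the lifts of a simple closed orbit $\ga$ have index zero, then no two distinct iterates of $\ga$ are freely homotopic in $M$.
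\end{lem}

\begin{proof}
We use positive $S^1$-equivariant symplectic homology over $\Q$. In a free homotopy class $\alpha$ of $M'$ it is the homology of a complex generated by the good closed orbits in $\alpha$, graded by $\mu$ \cite{BO,GG2}. With the standard twist of signs it is isomorphic to $H_*^{S^1}(\La_\alpha M',\La_\alpha M'\cap M';\Q)$ \cite{Vi2,Ab}. In degree zero this has dimension one for nontrivial $\alpha$, and zero otherwise. This proves the first claim.

There are only finitely many generators of degree $\pm1$, and all iterates of a hyperbolic orbit of index zero are good. So the number of such iterates in one class is bounded, uniformly in the class. Suppose that $\ga^k$ and $\ga^l$ are freely homotopic, with $k\ne l$. For every $t$ the $t+1$ iterates with exponents $k^il^{t-i}$ are then freely homotopic. The corresponding iterates of a lift lie in a number of classes bounded by the degree of the covering. For large $t$ this is a contradiction.
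\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{l:trans} it suffices to find a homoclinic orbit to a hyperbolic closed orbit in each non-empty open set $\mathcal U\subset\Sp(M)$. We may assume that $\|\Si\|$ is bounded on $\mathcal U$. Take $\Si\in\mathcal U$.

If $\Si$ has a non-hyperbolic closed orbit, then by Lemma \ref{l:ell} hypersurfaces in $\mathcal U$ have hyperbolic simple closed orbits of arbitrarily large period, and Theorem B applies. If all closed orbits of $\Si$ are hyperbolic and there are infinitely many simple ones, then their periods are unbounded, and Theorem B applies again.

There remains the case of finitely many simple closed orbits, all hyperbolic. It does not occur under (N). Indeed, $\pi_1(M')$ is then not cyclic, because $H_n(\pi_1(M');\Q)\neq0$. So it surjects onto $\Z^2$, and every nontrivial free homotopy class contains a closed orbit \cite[proof of Theorem A]{He}.

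So (H) holds. If some orbit over $M'$ has negative index, it satisfies (b). If some orbit has index zero, it satisfies (c) by Lemma \ref{l:zero}. In both cases Proposition \ref{p:main} applies. Otherwise all indices are positive, and $M'$ is simply connected by Lemma \ref{l:zero}. This contradicts Theorem C, which we prove next.
\end{proof}

\subsection{The simply connected case: generalizing Hingston}

Let $M$ be simply connected. Suppose, contrary to Theorem C, that $\Si$ has finitely many simple closed orbits $\ga_j$, all hyperbolic, with periods $\ell_j$ and indices $\mu_j\ge0$. By Lemma \ref{l:zero} all $\mu_j\ge1$.

Call $\ga_j^k$ \emph{oriented} if the negative bundle of its circle in Lemma \ref{l:index} is orientable. This does not depend on the steps. Indeed, the bundle varies continuously with the times $\tau_i$, and a step of time zero adds a copy of the orientable bundle $TM$. Now take $N$ equal steps with $k\mid N$. The group $\Z/k$ fixes the circle pointwise. The isotypic decomposition splits the negative bundle of $\ga_j^k$ into a complex bundle and the negative bundle of $\ga_j$ (for $k$ odd) or of $\ga_j^2$ (for $k$ even). So being oriented depends only on $j$ and the parity of $k$.

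Let $m_i$ be the number of oriented $\ga_j^k$ with $k\mu_j=i$. Then $m_0=0$, and $(m_i)_{i\ge1}$ is periodic. Put $b_i(\F)=\dim H_i^{S^1}(\La M,M;\F)$.

\begin{prop}\label{p:morse}
For every odd prime $\pp>\max\mu_j$ there are integers $t_i\ge0$ such that
\[
m_i=b_i(\F_\pp)+t_i+t_{i-1}\quad(0\le i<\pp),\qquad t_{-1}=t_{\pp-1}=0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the function.} Scale the metric so that $|p|\le r\le\sigma|p|$. Fix $\ep$ small and $a$ large. Let $\chi$ be a smooth function that vanishes near $0$ and equals $t^2/2$ for $t\ge\ep$, with $0\le\chi'\le2\ep$ on $[0,\ep]$ and $\chi'>0$ where $\chi>0$. Let $\phi$ be a non-decreasing cut-off function that vanishes on $[0,2\sqrt a]$ and equals $1$ near infinity. As in the sandwiching of \cite{He}, put
\[
H=(1-\phi(|p|))\,\chi(r)+\phi(|p|)\,\sigma^2|p|^2/2 .
\]
On $\{r\ge\ep\}$ we have $p\cdot\partial_pH\ge2H$, so the action of a $1$-periodic orbit there is at least its energy. Hence the $1$-periodic orbits of action at most $a$ are constants, of action $0$, and the $\ga_j^k$, of action $(k\ell_j)^2/2$.

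Let $N$ be a large multiple of $\pp$, and $\tau=1/N$. Let $W$ generate $\varphi_H^\tau$ on a large compact set and equal $\tau H$ outside it. Let $f$ be the discrete action \eqref{e:disc} with all $W_i=W$. Its domain $Y$ consists of the sequences for which all $v_i=\exp_{q_i}^{-1}q_{i+1}$ are shorter than the injectivity radius. The group $G=\Z/\pp$ acts on $Y$ by shifts and preserves $f$.

Consider the set where $f\le a$ and $|v_i-\partial_pW(q_i,p_i)|\le\tau$ for all $i$. On it $f\ge\tau\sum|p_i|^2/4-O(1)$, so $|v_i|=O(\sqrt\tau)$, and the set is compact in $Y$. At the other points with $f\le a$ the fiberwise gradient has norm at least $\tau$. Cutting off the horizontal part of the gradient away from this compact set, and normalizing, we get a complete invariant pseudo-gradient field. So equivariant Morse--Bott theory applies to $f$ below the level $a$.

\emph{Step 2: the coefficients.} Let $I=\Z[\zeta]$ with $\zeta=e^{2\pi i/\pp}$, on which the generator of $G$ acts by $\zeta$. We use Borel homology $H_*^G(\,\cdot\,;I)$, and for pairs in $Y$ we lower degrees by $nN$. The homology of a circle with coefficients in $I$ and monodromy $\zeta^e\ne1$ is $\F_\pp$ in degree zero. With monodromy $-\zeta^e$ it vanishes, since $1+\zeta^e$ is a unit. The fibration of Borel constructions with fiber $S^1/G$ therefore gives
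\[
H_*^G(\La M,M;I)\cong H_*^{S^1}(\La M,M;\F_\pp).
\]
For the same reason, if $\pp\nmid k$, the local homology of $\ga_j^k$ is $\F_\pp$ in degree $k\mu_j$ when the orbit is oriented, and zero otherwise. If $\pp\mid k$, it lies in degrees at least $k\mu_j\ge\pp$.

\emph{Step 3: sandwiching.} Let $f_1$ be the discrete action with $W=\tau|p|^2/2$. It is the energy of the broken geodesic through the $q_i$, plus a negative definite quadratic form in the translated variables $p_i$. By the Thom isomorphism, for $N$ large its sublevel pairs below $a$ have the Borel homology of the corresponding energy sublevel pairs of $\La M$. Put $\eta=2\ep^2$. For large $N$ and all $t\ge1$ we have
\[
f\le f_1+\eta,\qquad f_1(q,\sigma^2p)\le\sigma^2(f(q,p)+\eta),
\]
\[
f_1(q,tp)\le tf_1(q,p),\qquad f(q,tp)\le t(f(q,p)+\eta).
\]
Let $A(b)=H^G_*(\{f<b\},\{f<2\eta\};I)$, and let $B(b)$ be the Borel homology of the loops of energy less than $b$ relative to $M$. The first line gives maps
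\[
B(b-\eta)\to A(b)\to B(\sigma^2(b+\eta)).
\]
By the second line, their composites in both orders are induced by inclusions. Here we use that for small $\ep$ the lower levels stay below the first positive critical values.

In degrees at most $\pp$, the group $A(b)$ does not change once $b$ exceeds the actions of the finitely many orbits of index at most $\pp+1$. In these degrees $\varinjlim B(b)$ is finite-dimensional, and it is the image of $B(b)\to B(b')$ for a suitable large $b$ and all much larger $b'$. So if $a$ was chosen large enough, then $A_i(a)\cong H_i^{S^1}(\La M,M;\F_\pp)$ for $i\le\pp$. The Morse relations follow, where $t_i$ is the total length of the images of the boundary maps from degree $i+1$ to degree $i$ at the critical levels.

\emph{Step 4: $t_{\pp-1}=0$.} Since $\pp>\mu_j$ is prime, local homology in degree $\pp$ comes only from the circles of $\ga_j^\pp$ with $\mu_j=1$. These are fixed by $G$. The group $H_i(G;I)$ is $\F_\pp$ for even $i\ge0$ and zero for odd $i$, and the generator $\mathsf u$ of $H^2(G;\Z)$ acts surjectively on $H_*(G;I)$. So a local class $y$ of degree $\pp$ of such a circle equals $\mathsf u^l\cap y_l$, with $y_l$ in the local homology of the same circle and $l$ arbitrarily large.

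In degrees above $\dim Y$, the Borel homology of a sublevel pair is that of its fixed point set. The latter is naturally the sum of the $\F_\pp$-homology groups of the fixed pair in all degrees of the same parity. On $Y^G$ the function $f$ is $\pp$ times the discrete action with $N/\pp$ steps. By Lemma \ref{l:index} the circle of $\ga_j^{\pp k}$ has index $i_0+k\mu_j$ there, where $i_0=nN/\pp$. So the local homology of our circle in $Y^G$ lies in the degrees $i_0+1$ and $i_0+2$. The unshifted degree of $y_l$ is
\[
nN+\pp+2l\equiv i_0+1\pmod2,
\]
and therefore $y_l$ corresponds to a class of degree $i_0+1$. Its boundary has degree $i_0$, and it vanishes because all critical circles in $Y^G$ have index larger than $i_0$. Hence $\partial y=\mathsf u^l\cap\partial y_l=0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
For fixed $i$ and large $\pp$ we have $b_i(\F_\pp)=b_i(\Q)=:b_i$. So $b_i\le m_i$ is bounded, and by the Gysin sequence so are the rational Betti numbers of $\La M$. By Vigu\'e-Poirrier and Sullivan \cite{VS}, $H^*(M;\Q)=\Q[x]/(x^{e+1})$ with $x$ of some degree $d$. By \cite{Hi,Ra} the series $\sum b_it^i$ is then
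\[
t^{d-1}\Bigl(\frac1{1-t^2}+\frac{t^D}{1-t^D}\Bigr)\frac{1-t^{de}}{1-t^d},
\]
where $D=d(e+1)-2$ if $d$ is even, while $e=1$ and $D=d-1$ if $d$ is odd.

Let $P$ be an even period of $(m_i)$ that is divisible by $D$. Counting terms, we find a constant $\theta$ such that for all large multiples $J$ of $P$
\begin{equation}\label{e:sum}
\sum_{i\le J}(-1)^i(m_i-b_i)=\theta J+
\begin{cases}-de(e+1)/4&\text{if $d$ is even},\\ \phantom{-}(d-1)/2&\text{if $d$ is odd.}\end{cases}
\end{equation}
By Proposition \ref{p:morse} with $\pp$ much larger than $J$, the left side equals $t_J\in[0,m_J]$. Hence $\theta=0$, and $d$ is odd.

So $M$ is a rational homology sphere of odd dimension, and there is a map $S^d\to M$ of nonzero degree. For all large $\pp$ it induces an isomorphism on the equivariant $\F_\pp$-homology of the free loop spaces. On the round sphere the $k$-fold great circles form a nondegenerate critical manifold of even index $(2k-1)(d-1)$. If this index is at most $\pp$, then $k<\pp$. The manifold then contributes the homology of the Grassmannian of oriented planes in $\R^{d+1}$, which is torsion-free and lies in even degrees. Therefore $b_i(\F_\pp)=b_i$ for \emph{all} $i<\pp$.

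By Dirichlet's theorem we can choose a large prime $\pp\equiv1\pmod P$. With $J=\pp-1$, equation \eqref{e:sum} gives $t_{\pp-1}=(d-1)/2>0$. This contradicts Proposition \ref{p:morse}.
\end{proof}

\section{Evaluation}\label{s:eval}

\subsection{Spheres and Lie groups}

For $M=S^n$ one has $c(M,g)=1$, so \eqref{e:HB} gives no growth. For a product of $k$ spheres of dimension at least two it gives $n_R\ge k-1$ \cite[Chapter 5]{He}, and for tori and compact Lie groups it also gives a finite exponent. In all these cases Theorem A gives $N_R>0$ on an open and dense set. Katok's Finsler metrics on $S^n$ are nondegenerate and have finitely many closed geodesics \cite{Zi}. So nondegeneracy alone does not suffice.

\subsection{Large fundamental groups}

Condition (H) holds for $M_1\times M_2$ whenever $M_1$ is simply connected of positive dimension, and for $M_2\,\#\,(S^2\times S^{n-2})$ with $n\ge4$. Here $M_2$ is any closed manifold, so every finitely presented group occurs in Theorem A.

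\begin{proof}[Proof of the Corollary]
If $\pi_1(M)$ is virtually nilpotent, apply Theorem A. Suppose that it is not. A group as in (i) then has exponential conjugacy growth \cite{BC,BCLM,HO}, so $N_R\ge E(M)>0$ for all $\Si$ by \eqref{e:HA}, applied to the orientation cover if necessary. A group as in (ii) then has exponential growth, by Gromov's theorem on polynomial growth. So every Reeb flow on the spherization has positive entropy \cite{MS}.
\end{proof}

\appendix
\section{Orbits that are not hyperbolic}

\begin{lem}\label{l:ell}
If $\Si$ has a non-hyperbolic closed orbit, then every neighborhood of $\Si$ contains hypersurfaces with hyperbolic simple closed orbits of arbitrarily large period.
\end{lem}

\begin{proof}
By Section \ref{s:pert} it suffices to make Hamiltonian perturbations of the return map $P$ near its fixed point $0$ that are $C^k$-small for a given $k$.

We first perturb $dP(0)$. On the sum of the generalized eigenspaces with multipliers of modulus one, the logarithm of the unipotent part is a limit of elliptic elements that commute with the semisimple part, by the Jacobson--Morozov theorem. So we can make $dP(0)$ semisimple while keeping $2d>0$ multipliers on the unit circle. A further perturbation makes the multipliers $\lambda_1^{\pm1},\dots,\lambda_{n-1}^{\pm1}$ non-resonant.

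Next we cut off the remainder of a Birkhoff normal form of high order in a small ball. Then $P$ equals its truncated normal form near $0$. It preserves the central subspace, and acts there in action-angle variables by $(\vartheta,I)\mapsto(\vartheta+\nabla K(I),I)$. After a small change of $K$, the Hessian $B=D^2K$ is invertible near $0$.

Choose a small $I$ with positive entries such that $\nabla K(I)\in2\pi\Q^d$, with a large minimal period $q$. At the point $(0,I)$ the map $dP^q$ is the direct sum of a hyperbolic map and $\left(\begin{smallmatrix}1&qB\\0&1\end{smallmatrix}\right)$. Compose $P$ with a small Hamiltonian map that fixes this point, is supported away from the rest of its orbit, and has derivative $\left(\begin{smallmatrix}1&0\\ \ep B^{-1}&1\end{smallmatrix}\right)\oplus\mathrm{id}$ there, with $\ep>0$. The central block becomes conjugate to $d$ copies of a matrix in $SL_2(\R)$ of trace $2+q\ep$. So the periodic orbit is hyperbolic.
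\end{proof}

\end{document}
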